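\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Aup}{\mathcal{A}^{\rm up}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
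\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}

\title{Cluster structures on character varieties of orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A closed orbifold, or more generally a punctured surface with a conjugacy class at each puncture, has a $\GL_k$ character variety. We show that this variety is rational and carries a cluster structure whenever the eigenvalue multiplicities of the classes have no common factor. The same holds for $\SL_k$. No class needs to be regular and the eigenvalues need not be generic, so the orbifold points may have order smaller than $k$. For $\GL_k$, the initial torus consists of rank one local systems on an auxiliary closed surface, and the quiver records intersections of curves on that surface. For arbitrary multiplicities, we show that the $\GL_k$ character variety is birationally symplectomorphic to a twisted character variety of a closed surface, whose rank divides all of the multiplicities.
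\end{abstract}

\maketitle

\section*{Introduction}

Let $S$ be a punctured surface, and let $X$ denote the variety of rank $k$ local systems on $S$ whose monodromies at the punctures lie in prescribed conjugacy classes. When these classes have finite order, $X$ parametrizes local systems on a closed orbifold. Cluster coordinates on moduli of local systems are the basis of the approach to higher Teichm\"uller theory developed by Fock and Goncharov \cite{FG} and by Goncharov and Shen \cite{GS}.

Those coordinates are built from a complete invariant flag at every puncture. A regular matrix has finitely many such flags. A nonregular matrix has a positive-dimensional family of them, and the construction then does not give coordinates on $X$. The monodromy at an orbifold point of order $p$ is semisimple with at most $p$ eigenvalues, so it is never regular when $p<k$.

This threshold is visible in earlier work. Chekhov and Shapiro \cite{CS} found generalized cluster structures for orbifolds in rank two. Fraser \cite{Fraser} proposed a higher rank version of their exchange relation. He worked with cyclic symmetry loci in Grassmannians, which play the role of a disk with one orbifold point. His construction assumes $p\geq k$, and he left open which cluster formalism applies when $p<k$. Mellit \cite{Mellit} and Su \cite{Su1} constructed cell decompositions, and in particular an open torus in $X$, for generic semisimple classes of which at least one is regular. For a fixed closed orbifold, all of these hypotheses fail once $k$ exceeds the orders of the orbifold points.

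Some properties expected of cluster varieties have recently been proved in wider generality. Log Calabi--Yau compactifications are constructed in \cite{AB} in rank two and in \cite{Su2} for generic classes. The preprint \cite{OAI} proves potential density of integral points for quasi-unipotent classes in every rank. These statements do not give rationality or a cluster structure, and we do not use them.

\medskip

In this paper we replace regularity by an arithmetic condition. Let $d$ be the greatest common divisor of the eigenvalue multiplicities at all of the punctures. We call the classes {\sl indivisible} if $d=1$. A single simple eigenvalue is enough for this, and so is a single class with multiplicities $(2,3)$.

First, we give an algorithm which cuts the moduli stack into finitely many pieces (cf.~Theorem~\ref{thm:reduction}). Up to affine bundles, each piece is a stack of twisted local systems on a {\sl closed} surface. The algorithm works for arbitrary conjugacy classes and respects the symplectic form.

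Second, we deduce that $X$ is birationally symplectomorphic to a twisted character variety of a closed surface $\Sigma$, of rank dividing $d$ (cf.~Theorem~\ref{thm:birational}). In the indivisible case we obtain a birational morphism from the torus of rank one local systems on $\Sigma$ to $X$ (cf.~Theorem~\ref{thm:torus}). So $X$ is rational, and it has coordinates in which every trace function is a Laurent polynomial.

Third, we prove our main result: {\sl every indivisible $\GL_k$ or $\SL_k$ character variety has a cluster structure} (cf.~Theorem~\ref{thm:cluster}). Its coordinate ring is the intersection of the Laurent rings in one mutation class, or equivalently the degree zero part of an upper cluster algebra. For a closed hyperbolic orbifold with at least one orbifold point, this applies to the variety containing the Hitchin representations unless $k$ is a proper multiple of the least common multiple of the orders (cf.~Corollary~\ref{cor:hitchin}). We do not address positivity, mutation equivalence of the seeds coming from different choices, or surfaces with marked boundary.

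\medskip

Several ideas come from elsewhere. The objects on which the algorithm runs are a variant of the foams with flat connections of Gepner, Im, Khovanov, and Kitchloo \cite{GIKK}. Stratifying by relative positions and then discarding affine directions is Mellit's strategy \cite{Mellit}. In rank two our moves recover the abelianization of Gaiotto, Moore, and Neitzke \cite{GMN}. The statement of Theorem~\ref{thm:birational} is modeled on the theorem of King and Schofield for vector bundles on curves \cite{KS}. The passage from a torus to a seed follows the geometric view of mutation in \cite{GHK,HK}, where a 2-form constrains the divisors that can be added to a torus; see also \cite{GLS}. We have not compared our algorithm with the method of \cite{OAI}.

\medskip

{\it Organization.} Section~\ref{secn:charvar} introduces character varieties. Section~\ref{secn:background} reviews cluster algebras, affine bundles, and configurations of subspaces. Section~\ref{secn:nets} defines {\sl nets}, the objects of our induction, and Section~\ref{secn:reduction} carries out the induction. Section~\ref{secn:tori} constructs the birational models. Section~\ref{secn:clusters} proves the main theorem. Section~\ref{secn:examples} treats orbifolds and other examples. Section~\ref{secn:proofs} contains one postponed proof.

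\section{Character varieties}\label{secn:charvar}

We fix notation for the varieties we study and recall their symplectic structure.

Let $S$ be a closed connected oriented surface with $r\geq1$ open disks removed. We call the boundary circles {\sl punctures}. Let $G$ be $\GL_k(\C)$ or $\SL_k(\C)$, and let $C_1,\dots,C_r\subset G$ be arbitrary conjugacy classes.

\begin{defn}\label{defn:charvar}
Consider the irreducible representations $\pi_1(S)\to G$ whose monodromy at the $j$th puncture lies in $C_j$, up to conjugacy. Let $X^\circ$ be a connected component of this variety. The corresponding {\sl character variety} $X$ is the normalization of the closure of $X^\circ$ in $\Hom(\pi_1(S),G)/\!\!/G$. When all $C_j$ are scalar, we call $X$ a {\sl twisted character variety of a closed surface}.
\end{defn}

The variety $X^\circ$ is smooth, with tangent space the image of $H^1(S,\partial S;\mathfrak g)$ in $H^1(S;\mathfrak g)$. Cup product and trace define a symplectic form $\omega$ on it, the {\sl Goldman form} \cite{Goldman,GHJW}. The affine variety $\Hom(\pi_1(S),G)/\!\!/G$ has an algebraic Poisson structure, and $(X^\circ,\omega)$ is one of its symplectic leaves \cite{AKM,FR}.

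Classes with $\prod_j\det C_j=1$ are {\sl generic} if, for $0<k'<k$, no choice of $k'$ eigenvalues from each class has total product $1$. For generic semisimple classes every representation is irreducible, so $X=X^\circ$ is smooth and affine \cite{HLRV}.

\begin{defn}
The {\sl multiplicities} of the class of a matrix $g$ are the nonzero numbers
\[
\dim\ker(g-\lambda)^t-\dim\ker(g-\lambda)^{t-1},\qquad \lambda\in\C,\ t\geq1.
\]
For semisimple $g$ these are the dimensions of the eigenspaces. We write $d$ for the greatest common divisor of all multiplicities of $C_1,\dots,C_r$. The classes are {\sl indivisible} if $d=1$.
\end{defn}

The closest previous result is the following. It is not used in our proofs.

\begin{thm}[{\cite{Mellit}, \cite[Theorem 2.10]{Su1}}]
Let $G=\GL_k$. If the classes are generic and semisimple, and one of them has $k$ distinct eigenvalues, then $X$ contains a dense open torus.
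\end{thm}

It is convenient to encode a class by a partial flag. List the roots of its minimal polynomial, with repetition, as $\lambda_1,\dots,\lambda_w$. For $g$ in the class, the subspaces
\begin{equation}\label{eq:flag}
V_a={\rm im}\prod_{b\leq a}(g-\lambda_b)
\end{equation}
form a flag $V_0\supset\dots\supset V_w=0$. The matrix $g$ acts on $V_{a-1}/V_a$ by the scalar $\lambda_a$, and the dimensions of these quotients are the multiplicities.

\begin{defn}\label{defn:flagged}
A {\sl flagged local system} is a rank $k$ local system on $S$ with an invariant flag at each puncture, having the dimensions and scalars just described. We denote their moduli stack by $\cM$.
\end{defn}

For any flagged local system, the right side of \eqref{eq:flag} is contained in the left. Equality for all $a$ is an open condition, and it holds exactly when the monodromy lies in the given class. So for $G=\GL_k$, the local systems in $X^\circ$ form a smooth irreducible open substack $\cM^\circ\subset\cM$, which is a $\C^*$-gerbe over $X^\circ$.

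\section{Background}\label{secn:background}

This section contains the facts about cluster algebras, stacks, and linear algebra that we need.

\subsection{Upper cluster algebras}\label{subsecn:bgclusters}
Let $\tilde B=(b_{ji})$ be a $t\times s$ extended exchange matrix with no zero column, and let $c=(c_1,\dots,c_s)\in(\C^*)^s$. We use the seed with extended cluster $x_1,\dots,x_t$ and exchange relations
\[
x_ix_i'=c_i\prod_jx_j^{[b_{ji}]_+}+\prod_jx_j^{[-b_{ji}]_+},\qquad i=1,\dots,s.
\]
Thus the $c_i$ are principal coefficients which have been specialized to numbers. The {\sl upper cluster algebra} $\Aup(\tilde B,c)$ is the intersection of the Laurent polynomial rings of all extended clusters.

In every seed the exchange relation has the form
\begin{equation}\label{eq:exchange}
x_ix_i'={\rm const}\cdot(1+y_i)\prod_jx_j^{[-b_{ji}]_+},\qquad y_i={\rm const}\cdot\prod_jx_j^{b_{ji}}.
\end{equation}
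By \cite[Proposition 3.9]{FZ}, mutation at $i$ acts on the $y$-variables by
\begin{equation}\label{eq:ymutation}
y_i'=y_i^{-1},\qquad y_j'=y_j\,y_i^{[b_{ij}]_+}(1+y_i)^{-b_{ij}}\quad(j\neq i).
\end{equation}
If a sublattice $M\subset\Z^t$ contains the columns of $\tilde B$, then all cluster variables are homogeneous for the grading by $\Z^t/M$. Passing to degree zero is the usual way to obtain cluster Poisson varieties with fixed Casimirs from cluster algebras \cite{GHK}.

\subsection{Contractions}
All stacks are algebraic and of finite type over $\C$. An {\sl affine bundle} is a torsor under a vector bundle. A {\sl tower} is a finite composition of affine bundles.

\begin{defn}
A morphism $f\colon\cZ\to\cL$ is a {\sl contraction} if there is a tower $\tau\colon\cW\to\cZ$ such that $f\tau$ is also a tower.
\end{defn}

\begin{lem}\label{lem:contraction}
Contractions are stable under base change and composition. If $f\colon\cZ\to\cL$ is a contraction, then every morphism to $\cL$ from an affine scheme, or from the classifying stack $BH$ of a torus, lifts to $\cZ$.
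\end{lem}

\begin{proof}
Base change is clear. If $\cZ\to\cL$ and $\cL\to\cL'$ are contractions with towers $\cW$ and $\cW'$, use $\cW\times_\cL\cW'$ for the composite. Vector bundles on an affine scheme or on $BH$ have no first cohomology. So a morphism from either one lifts through each stage of $\cW\to\cL$.
\end{proof}

\subsection{Pairs and triples of subspaces}\label{subsecn:subspaces}
A {\sl grid} is a commutative $3\times3$ diagram of vector spaces, or of vector bundles, whose rows and columns are short exact. Two subspaces $A,B\subset V$ determine the grid
\[
(V;A,B)\ =\quad
\begin{matrix}
A\cap B&\to&A&\to&A/(A\cap B)\\
\downarrow&&\downarrow&&\downarrow\\
B&\to&V&\to&V/B\\
\downarrow&&\downarrow&&\downarrow\\
B/(A\cap B)&\to&V/A&\to&V/(A+B),
\end{matrix}
\]
and every grid has this form. We call $V$ the {\sl center}. The six rows and columns are {\sl lines}; two are {\sl middle} and four are {\sl outer}. The outer lines form the {\sl rim}. A line is {\sl proper} if both of its end terms are nonzero. A {\sl splitting} of a grid identifies it with the direct sum of its four corners, inducing the identity on each corner.

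\begin{lem}\label{lem:rim}
Given splittings of the four outer lines of a grid, the splittings of the grid which induce them form a torsor under $\Hom(V/(A+B),A\cap B)$. So do the isomorphisms between two grids which extend a given isomorphism of rims.
\end{lem}

\begin{proof}
Put $Q=V/(A+B)$. Two of the given splittings are complements to $A\cap B$ in $A$ and in $B$. The other two combine into a section
\[
Q\to V/A\times_QV/B=V/(A\cap B).
\]
It remains to lift this section to $V$, and the lifts form the stated torsor. For the second claim, split the two rims compatibly and apply the first claim. This shows that extensions exist locally. Two extensions differ by an automorphism $1+\phi$, where $\phi$ kills $A+B$ and has image in $A\cap B$.
\end{proof}

Triples of subspaces are classified by the representation theory of the quiver $D_4$ \cite{Gabriel}. Over any field, each triple $(V;A_1,A_2,A_3)$ is isomorphic to a {\sl standard triple}
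\begin{equation}\label{eq:triple}
V=\bigoplus_{I\subset\{1,2,3\}}V_I\ \oplus\ W\otimes\frac{\langle e_1,e_2,e_3\rangle}{\langle e_1+e_2+e_3\rangle},\qquad
A_i=\bigoplus_{I\ni i}V_I\ \oplus\ W\otimes e_i.
\end{equation}
So the stack of triples of given dimensions is a finite union of locally closed orbits.

\begin{lem}\label{lem:triple}
Let $\cT$ be such an orbit and let $L=\prod_I\GL(V_I)\times\GL(W)$. The morphism $BL\to\cT$ given by \eqref{eq:triple} is a tower.
\end{lem}

\begin{proof}
Let $J$ be the radical of the endomorphism algebra of the triple. Then $\cT$ is the classifying stack of $L\ltimes(1+J)$. Filter this group by the subgroups $L\ltimes(1+J^a)$. Each successive coset space is $J^a/J^{a+1}$ with an affine linear action.
\end{proof}

\section{Nets}\label{secn:nets}

A flagged local system can be pictured as a surface whose sheets branch near the punctures, each sheet splitting into a subspace and a quotient. Our induction needs branched surfaces in which the branching curves may cross. Grids describe the crossings.

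\subsection{Nets and their local systems}

\begin{defn}\label{defn:net}
A {\sl net} $\Phi$ consists of three pieces of data.

(1) A finite set of grid shapes, that is, of ranks for the nine entries of a grid. Every line has a sign. The two middle lines of a grid have opposite signs, and each outer line has the sign of the middle line that it crosses.

(2) A matching of some of the lines in pairs. Matched lines have the same ranks and opposite signs. Every proper line is matched.

These data define a {\sl boundary graph}, whose vertices are the nonzero entries. A matched pair of lines contributes edges joining their corresponding nonzero entries. An unmatched nonzero line has exactly two nonzero entries, and contributes an edge joining them. Edges contributed by a positive line point away from its middle entry and toward its end entries; for a negative line the directions are reversed. Each entry lies on two lines, and by (1) it has one incoming and one outgoing edge. So the graph is a union of oriented circles.

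(3) A compact oriented surface $\Sigma$ whose oriented boundary is this graph. Its components are called {\sl sheets}. Each sheet has a positive rank, equal to the rank of every entry on its boundary. Finitely many interior points of $\Sigma$ are marked by scalars in $\C^*$.
\end{defn}

\begin{defn}
A {\sl local system on $\Phi$} consists of a grid of each given shape, an isomorphism of short exact sequences for each matched pair, and an extension of the resulting local system on $\partial\Sigma$ to the complement of the marked points in $\Sigma$. The extension must have the given ranks, and its monodromy at each marked point must be the given scalar. We write $\cM(\Phi)$ for the moduli stack of these objects.
\end{defn}

A net without grids is a closed surface, possibly disconnected, with ranks and marked points.

A {\sl kink} is a grid of the shape $(V;A,A)$ with $0\neq A\neq V$, whose outer lines are left unmatched. It amounts to an isomorphism between its two middle lines.

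\begin{lem}\label{lem:initialnet}
The stack $\cM$ of flagged local systems equals $\cM(\Phi)$ for a net $\Phi$ in which every multiplicity is the rank of a sheet.
\end{lem}

\begin{proof}
Match the two middle lines of a kink to each other. The result has three boundary circles and describes a short exact sequence of local systems on a circle. At each puncture, use one such kink for each sequence $V_a\to V_{a-1}\to V_{a-1}/V_a$ with $1\leq a<w$. Attach $S$ to the circle carrying $V_0$. For $1\leq a<w-1$, join the two circles carrying $V_a$ by an annulus. The remaining circles carry the quotients $V_{a-1}/V_a$ for $1\leq a\leq w$. Cap them with disks marked by $\lambda_a$. If $w=1$, simply cap the puncture with a marked disk.
\end{proof}

\subsection{The 2-form}
Let $K$ be the function field of a complex variety and let $V$ be a $K$-vector space. The connections $V\to V\otimes\Omega^1_{K/\C}$ form an affine space over $\End(V)\otimes\Omega^1_{K/\C}$. The latter has the alternating pairing $\langle\alpha,\beta\rangle=\tr(\alpha\wedge\beta)$. We define the {\sl area} of an oriented triangle of connections to be
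\[
\tfrac12\langle\nabla_1-\nabla_0,\nabla_2-\nabla_0\rangle\in\Omega^2_{K/\C}.
\]

Now take a $K$-point of $\cM(\Phi)$. On each grid choose a connection, meaning connections on the entries which commute with the maps. These exist because grids split. Triangulate $\Sigma$, using the edges of the boundary graph as boundary edges, and choose a connection at each interior vertex. Constant scalars act trivially on connections. So parallel transport lets us compare the three connections on any triangle, regardless of marked points. Let $\omega_\Phi\in\Omega^2_{K/\C}$ be the total area of the triangles.

\begin{lem}\label{lem:form}
The form $\omega_\Phi$ does not depend on these choices. It is regular on any smooth variety over which the local system is defined. For the net of Lemma~\ref{lem:initialnet}, it agrees on $\cM^\circ$ with the pullback of the Goldman form.
\end{lem}

\begin{proof}
Move each connection $\nabla_v$ in a direction $\alpha_v$. The derivative of the area of a triangle is the sum of
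\begin{equation}\label{eq:variation}
\tfrac12\langle\alpha_v+\alpha_w,\nabla_w-\nabla_v\rangle
\end{equation}
over its edges $v\to w$. Interior edges cancel. On the edge of an unmatched line we have $\nabla_v=\nabla_w$. For a matched pair, both arguments in \eqref{eq:variation} are endomorphisms of a short exact sequence. The middle edge is directed opposite to the end edges, so these terms cancel by additivity of the trace. The total area is thus a quadratic function of the connections with zero derivative, and it is constant. It is unchanged by subdividing a triangle or flipping a diagonal, so it does not depend on the triangulation.

Over a local ring of a smooth variety all of the connections can be chosen regular. This gives the second claim.

For the last claim, choose at each puncture a basis in which the monodromy is a constant matrix. The connection making this basis flat commutes with the monodromy and preserves the flag \eqref{eq:flag}. Use the induced connections on the kinks, annuli, and disks at that puncture. These sheets then have area zero. On $S$, the differences $\nabla_w-\nabla_v$ form a cocycle $u$ vanishing on $\partial S$, which represents the derivative of the family of local systems up to sign. The area of $S$ is $\frac12\tr(u\cup u)$ evaluated on the fundamental class, and this is the Goldman form.
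\end{proof}

The same computation shows that for a net without grids, $\omega_\Phi$ is the cup product form of $\Sigma$. We will also use that a boundary edge whose two ends carry the same connection can be collapsed without changing the area.

\section{Reduction to closed surfaces}\label{secn:reduction}

We show that the grids can be removed from any net, at the cost of stratifying and contracting.

\begin{defn}\label{defn:reduces}
A net $\Phi$ {\sl reduces to} nets $\Phi_1,\dots,\Phi_n$ if $\cM(\Phi)$ is partitioned into locally closed substacks $\cZ_a$ with contractions $f_a\colon\cZ_a\to\cM(\Phi_a)$ such that:
\begin{enumerate}
\item $\omega_\Phi=f_a^*\omega_{\Phi_a}$ on every $K$-point of $\cZ_a$, and
\item the rank of each sheet of $\Phi$ is a sum of ranks of sheets of $\Phi_a$, with repetition allowed.
\end{enumerate}
\end{defn}

Reductions can be composed, by Lemma~\ref{lem:contraction}. The goal of this section is the following.

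\begin{thm}\label{thm:reduction}
Every net reduces to nets without grids.
\end{thm}

We use three moves, which resemble the Reidemeister moves for the branching curves. Call a grid {\sl proper} if both of its middle lines are proper.

\begin{lem}\label{lem:tidy}
Inserting a kink between two matched proper lines does not change $\cM(\Phi)$, the form $\omega_\Phi$, or the set of ranks of sheets. Without changing these, and without increasing the largest rank of a grid entry, we can make all grids proper.
\end{lem}

\begin{proof}
An inserted kink only subdivides three boundary edges. To compare the forms, give it the connection of one of the adjacent lines.

Next we unmatch all improper lines. For zero lines there is nothing to do. Otherwise the two lines have nonzero entries $x,y$ and $x',y'$, and $xx'$ and $yy'$ are oppositely directed boundary edges. Attach a rectangle to $\Sigma$ along these two edges. Its other sides are the edges $xy$ and $x'y'$ of the now unmatched lines. Trivial monodromy around the rectangle says exactly that we have an isomorphism of the two lines. The rectangle has area zero.

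A grid with exactly one proper middle line is now just an isomorphism between two parallel proper lines of opposite signs. Replace it by a kink. A nonzero grid with no proper middle line is a boundary circle with trivial monodromy. Delete it and cap the circle with a disk. Finally, delete the zero grids.
\end{proof}

Call a sheet {\sl central} if it has nonempty boundary and each of its boundary vertices is the center of a proper grid. Along each boundary edge of a central sheet, the local system has a distinguished proper nonzero subspace.

\begin{lem}[Cutting a sheet]\label{lem:cut}
Let $F$ be a central sheet. Let $\gamma\subset F$ be a properly embedded arc which avoids the marked points and the vertices. Then $\Phi$ reduces to nets in which $F$ is cut along $\gamma$, and each copy of $\gamma$ is collapsed to the center of a new proper grid. The other sheets are kept, and the additional sheets have smaller rank than $F$.
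\end{lem}

\begin{proof}
After inserting a kink if necessary, $\gamma$ joins two distinct edges. They come from matched pairs $(\ell_1,\ell_2)$ and $(\ell_1',\ell_2')$. Number these so that $\ell_1$ and $\ell_1'$ lie on the same side of $\gamma$. These two lines have opposite signs because $F$ is oriented.

Parallel transport along $\gamma$ puts the two distinguished subspaces $A,B$ in a single space $V$. Partition $\cM(\Phi)$ according to $\dim(A\cap B)$ and fix one stratum. On it we have a grid $(V;A,B)$ of constant shape.

To define the new net $\Phi'$, add two grids $G_1,G_2$ of this shape. Match the middle lines of $G_i$ with $\ell_i$ and $\ell'_i$. This gives $G_1$ and $G_2$ opposite signs, so we may match each outer line of $G_1$ with the same line of $G_2$. The four boundary edges carrying $A$, $V/A$, $B$, and $V/B$ are each subdivided into three. The boundary of $F$ changes as in the statement. Each nonzero corner of the grid gives a new circle with two edges, which we cap with a disk.

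The new disks force the four isomorphisms of outer lines to agree at the corners. So a point of $\cM(\Phi')$ includes an isomorphism between the rims of $G_1$ and $G_2$. A point of our stratum is the same data together with an extension to an isomorphism $G_1\cong G_2$, which reglues $F$ along $\gamma$. By Lemma~\ref{lem:rim}, the stratum is an affine bundle over $\cM(\Phi')$.

To compare the forms, insert kinks in $\Phi$ at the two ends of $\gamma$. Use a single connection on $(V;A,B)$ for these kinks and for $G_1$ and $G_2$. The two total areas then differ only by collapsed edges and by disks on which the connection is constant.
\end{proof}

\begin{lem}[Removing a triangle]\label{lem:triangle}
Let $F$ be a central sheet which is a disk with three boundary vertices. Then $\Phi$ reduces to nets in which $F$ and its three grids are deleted, the other sheets are kept, and all new grid entries and new sheets have smaller rank than $F$.
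\end{lem}

We prove Lemma~\ref{lem:triangle} in Section~\ref{secn:proofs}.

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
We induct on the largest rank $\nu$ of a grid entry. By Lemma~\ref{lem:tidy} we may assume that all grids are proper. The center of a proper grid has larger rank than its other entries. Hence every sheet of rank $\nu$ with nonempty boundary is central.

Use Lemma~\ref{lem:cut} to cut these sheets into disks. If a disk has $n>3$ boundary vertices, cut along an arc separating two consecutive vertices from the rest. This gives a triangle and a disk with $n-1$ vertices. If a disk has fewer than three vertices, insert kinks. Throughout, every entry of rank $\nu$ remains the center of a proper grid. After finitely many steps, all entries of rank $\nu$ lie on central triangles. Remove these one at a time by Lemma~\ref{lem:triangle}. In each of the resulting nets, all grid entries have rank less than $\nu$.
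\end{proof}

\section{Birational models of $X$}\label{secn:tori}

We apply Theorem~\ref{thm:reduction} to flagged local systems and examine the stratum which contains the generic point of $X$.

\begin{thm}\label{thm:birational}
Let $G=\GL_k$ and let the classes be arbitrary. There is a birational map, preserving the Goldman forms, between $X$ and a twisted $\GL_e$ character variety of a closed connected oriented surface $\Sigma$. The rank $e$ divides $d$.
\end{thm}

\begin{thm}\label{thm:torus}
Let $G=\GL_k$ or $\SL_k$ and let the classes be indivisible. Then there is a birational morphism $\sigma\colon T\to X$ from an algebraic torus, and $\sigma^*\omega$ is an integer combination of the forms $d\log z\wedge d\log z'$ for characters $z,z'$ of $T$. In particular, $X$ is rational.

For $\GL_k$, the character lattice of $T$ is $H_1(\Sigma,\Z)$ and $\sigma^*\omega$ is given by the intersection pairing of $\Sigma$.
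\end{thm}

Take $G=\GL_k$ for now. Apply Theorem~\ref{thm:reduction} to the net of Lemma~\ref{lem:initialnet}, and let $\cZ$ be the stratum containing the generic point of $\cM^\circ$. Since $\cM^\circ$ is reduced, $\cZ$ contains a nonempty open substack $\cU\subset\cM^\circ$. We have a contraction
\[
f\colon\cZ\to\cL,
\]
where $\cL$ is the stack of local systems on a closed surface $\Sigma$ with marked points. A priori $\Sigma$ is disconnected and $f$ has large fibers. Nondegeneracy of $\omega$ rules out both.

\begin{lem}\label{lem:fibers}
The image $f(\cU)$ is a smooth open substack of $\cL$. For a $\C$-point $y\in f(\cU)$, all objects of $\cZ$ over $y$ are isomorphic, and $\Aut(y)$ contains no two-dimensional torus.
\end{lem}

\begin{proof}
Let $\tau\colon\cW\to\cZ$ be the tower associated with $f$. Then $f(\cU)$ is the image of the smooth stack $\tau^{-1}(\cU)$ under the smooth morphism $f\tau$. So it is open and smooth.

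Choose a smooth morphism $Y\to f(\cU)$ from an irreducible variety, and a point of $Y$ mapping to $y$. Then $\tilde Y=\cW\times_\cL Y$ is a tower over $Y$. Let $\tilde Y'\subset\tilde Y$ be the preimage of $\cU$. The morphism $\pi\colon\tilde Y'\to X^\circ$ is smooth and $\omega$ is nondegenerate, so the kernel of $\pi^*\omega$ is the kernel of $d\pi$. By Definition~\ref{defn:reduces}(1), $\pi^*\omega$ is the pullback of a form on $Y$. Therefore $d\pi$ vanishes along the fibers of $\tilde Y'\to Y$.

The fiber $\tilde Y_y$ is irreducible and meets $\tilde Y'$. So all trace functions are constant on $\tilde Y_y$. A representation with the character of an irreducible representation is isomorphic to it, and its flags are then determined by \eqref{eq:flag}. Since $\tau$ is surjective, all objects over $y$ are isomorphic. They have automorphism group $\C^*$.

If $H\subset\Aut(y)$ is a torus, lift $BH\to\cL$ to $\cZ$ by Lemma~\ref{lem:contraction}. The inclusion of $H$ then factors through the automorphism group of an object over $y$, so $\dim H\leq1$.
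\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:birational}]
Each sheet of $\Sigma$ contributes a factor $\C^*$ to $\Aut(y)$. By Lemma~\ref{lem:fibers}, $\Sigma$ is connected and every $y\in f(\cU)$ is indecomposable. Let $h$ be the genus of $\Sigma$ and let $e$ be its rank. By Definition~\ref{defn:reduces}(2), $e$ divides every multiplicity.

We have $\cL=[R/\GL_e]$, where $R\subset\GL_e^{2h}$ is defined by $\prod_i[a_i,b_i]=q$ for a scalar $q$ with $q^e=1$. Let $R'\subset R$ be the smooth irreducible open subset lying over $f(\cU)$. Affine open subsets of $R'$ lift to $\cZ$. By Lemma~\ref{lem:fibers}, these lifts glue to a dominant morphism $R'\to X^\circ$ whose nonempty fibers are the conjugation orbits. It pulls $\omega$ back to the cup product form of $\Sigma$. It remains to show that the general point $y$ of $R'$ is irreducible. For then an open subset of a twisted character variety of $\Sigma$ maps injectively and dominantly, hence birationally, to $X^\circ$.

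If $h=0$, indecomposability forces $e=1$. Suppose $h\geq1$. Since $R$ is locally cut out by $e^2-1$ equations,
\begin{equation}\label{eq:lower}
\dim X\geq(2h-2)e^2+1+\dim\Aut(y).
\end{equation}
Over a finite extension of $\C(R')$, the tautological local system has a composition series with absolutely irreducible factors, say of ranks $e_1,\dots,e_c$. Choose connections which preserve this series. By additivity of the trace, the form is the sum of the forms of the factors. The $a$th summand is pulled back from a twisted character variety of dimension $(2h-2)e_a^2+2$. The sum has rank $\dim X$, so
\begin{equation}\label{eq:upper}
\dim X\leq(2h-2)\sum_ae_a^2+2c.
\end{equation}
Suppose $c\geq2$. If $h\geq2$, then \eqref{eq:lower} contradicts \eqref{eq:upper}, because $e^2-\sum e_a^2\geq c(c-1)$. If $h=1$, nonisomorphic irreducibles have no nonsplit extensions, by Poincar\'e duality and $\chi(\Sigma)=0$. Indecomposability then makes all of the factors isomorphic, so the form has rank at most $2$. But $y$ has a nonscalar endomorphism, mapping its top factor onto its bottom factor, and \eqref{eq:lower} gives $\dim X\geq3$. Hence $c=1$.
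\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:torus}]
For $\GL_k$ we now have $e=1$. So $R$ is the torus $T=(\C^*)^{2h}$, with the form $\sum_id\log a_i\wedge d\log b_i$. Since $T$ is affine, Lemma~\ref{lem:contraction} lifts {\sl all} of $T$ to $\cZ\subset\cM$. This extends the birational morphism $R'\to X^\circ$ to a morphism from $T$ to the closure of $X^\circ$. It factors through the normalization $X$.

Now let $X^\circ$ be a component for $\SL_k$, and let $\hat X^\circ$ be the component for $\GL_k$ which contains it. Let $H$ be the torus of rank one local systems on the closed surface underlying $S$. The determinant is a morphism $\hat X^\circ\to H$, and $X^\circ$ is a component of the fiber over $1$. Tensoring with elements of $H$ preserves $\hat X^\circ$ and $\omega$, and permutes the fibers transitively. So we may replace $X^\circ$ by a component of a general fiber. Such a component meets the open set over which the morphism $\hat T\to\hat X$ just constructed is an isomorphism. The composite $\hat T\to H$ is a morphism between tori, so its fibers are finite unions of cosets of a subtorus. One of these cosets maps birationally to $X$, and the form restricts to it with integer coefficients.
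\end{proof}

\section{Clusters and character varieties}\label{secn:clusters}

We now extend the torus $T$ to a cluster structure. Our main theorem is as follows.

\begin{thm}\label{thm:cluster}
Let $G=\GL_k$ or $\SL_k$, and let $X$ be a character variety with indivisible classes. There are an extended exchange matrix $\tilde B$, coefficients $c$, and a grading as in Section~\ref{subsecn:bgclusters} such that
\[
\C[X]\ \cong\ \Aup(\tilde B,c)_0.
\]
For every seed $\bs$, the Laurent monomials of degree zero are the characters of a torus $T_\bs$. This torus has a birational morphism to $X$, and $\omega$ has constant coefficients in its logarithmic coordinates. Moreover:
\begin{enumerate}
\item For $\GL_k$, the exchange matrix is skew-symmetric. It is the intersection matrix of a finite family of oriented simple closed curves on $\Sigma$.
\item For generic semisimple classes, the $T_\bs$ are open subsets of $X$ and cover it up to codimension two.
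\end{enumerate}
\end{thm}

The initial seed will be read off from the divisors of $X$ which are missing from $T$. We first classify the possible divisors.

\subsection{Symplectic valuations}
Put $K=\C(X)=\C(T)$. Let $M$ and $N$ be the character and cocharacter lattices of $T$, and write $z^u$ for the character $u\in M$. We view $\omega$ as a nondegenerate integral skew form on $N$.

Let $v$ be the order of vanishing along a prime divisor $D$ on some normal variety with function field $K$. We call $v$ {\sl symplectic} if $\omega$ is regular and nondegenerate at the generic point of $D$.

\begin{lem}\label{lem:divisors}
Every prime divisor $D\subset X$ is symplectic.
\end{lem}

\begin{proof}
The closure of the leaf $X^\circ$ is a Poisson variety. In characteristic zero, the normalization of a Poisson variety is Poisson \cite{Kaledin}. So $\omega^{-1}$ is regular along $D$, and it is enough to show that $\omega$ is regular there.

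Let $Y_0$ be the normalized closure of the preimage of $X^\circ$ in $\Hom(\pi_1(S),G)$. The quotient $Y_0/\!\!/G$ is normal, and is finite and birational over the closure of $X^\circ$. So it equals $X$, and $Y_0\to X$ is surjective. Define $Y$ in the same way using representations equipped with flags as in Definition~\ref{defn:flagged}. Then $Y\to Y_0$ is proper and birational, so $Y\to X$ is surjective too.

Let $t$ be a local equation of $D$. Some component $D'$ of the divisor of zeros of $t$ on $Y$ dominates $D$. By Theorem~\ref{thm:torus}, at the generic point of $D$ we can write $\omega=d\log t\wedge\eta+\eta'$ with $\eta,\eta'$ regular. By Lemma~\ref{lem:form}, the pullback of $\omega$ is regular along $D'$. Its residue is $\ord_{D'}(t)\,\eta|_{D'}$. Therefore $\eta|_D=0$, and $\omega$ is regular along $D$.
\end{proof}

A {\sl primitive monomial} is a function $y=cz^m$ with $c\in\C^*$ and $m\in M$ primitive. It determines a primitive $n\in N$ and a positive integer $\delta$ by
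\[
\omega(n,\cdot)=\delta m.
\]
Note that $\langle n,m\rangle=0$. Choose coordinates $z_1,\dots,z_{2h}$ on $T$ in which $n=(1,0,\dots,0)$ and $z_2=z^m$. Then
\begin{equation}\label{eq:adapted}
\omega=\delta\,d\log z_1\wedge d\log z_2+(\text{terms not involving }z_1).
\end{equation}
For $a\in\Z$, let $T(y,a)$ be the torus with function field $K$ whose characters are
\[
z^u(1+y)^{-a\langle n,u\rangle},\qquad u\in M.
\]
By \eqref{eq:adapted}, $\omega$ has the same coefficients on $T(y,a)$ as on $T$. So the valuation $v_{y,a}$ of the prime divisor $\{1+y=0\}\subset T(y,a)$ is symplectic. For Laurent polynomials $f_j$ in $z_2,\dots,z_{2h}$, we have
\begin{equation}\label{eq:valuation}
v_{y,a}\Big(\sum_jz_1^jf_j\Big)=\min_j\big(aj+\ord_{1+y}f_j\big).
\end{equation}
In particular $v_{y^{-1},a}=v_{y,-a}$.

\begin{lem}\label{lem:classify}
A symplectic valuation $v$ is either a prime divisor of $T$, or equals $v_{y,a}$ for a primitive monomial $y$ and an integer $a\geq1$. In the second case $(y,a)$ is determined by the conditions
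\[
v(z^u)=a\langle n,u\rangle\ \text{ for all }u\in M,\qquad v(1+y)>0.
\]
\end{lem}

\begin{proof}
Let $D$ be the divisor of $v$. If all $v(z^u)$ vanish, the birational map to $T$ is defined at the generic point of $D$. It preserves a nondegenerate form, so it is \'etale there. Thus $D$ is a divisor of $T$.

Otherwise $v(z^u)=a\langle n,u\rangle$ for a unique primitive $n$ and $a\geq1$. Use coordinates as in \eqref{eq:adapted}. The residue of $\omega$ along $D$ is $a\delta\,d\log z_2|_D$, and it vanishes. So $z_2$ is constant on $D$, and there is a unique $y=cz_2$ with $b:=v(1+y)>0$. Up to a constant, the top power of $\omega$ is
\[
\frac{1+y}{y}\ d\log z_1\wedge d\log(1+y)\wedge d\log z_3\wedge\dots\wedge d\log z_{2h}.
\]
A wedge of logarithmic differentials has at most a simple pole, so this form vanishes to order at least $b-1$. Hence $b=1$. Now $v$ vanishes on all characters of $T(y,a)$. By the first paragraph it is a divisor of $T(y,a)$, necessarily $\{1+y=0\}$.
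\end{proof}

\subsection{Mutation}
By a {\sl $y$-seed} $\bs$ we mean a torus $T_\bs$ with function field $K$ and character lattice $M$, on which $\omega$ has the given coefficients, together with a finite list of primitive monomials $y_1,\dots,y_s$ on $T_\bs$. The list may have repetitions. With $m_i,n_i,\delta_i$ as above, set
\[
b_{ji}=\langle n_j,m_i\rangle.
\]
This matrix is skew-symmetrizable, because $\delta_ib_{ji}=\omega(n_i,n_j)$.

To mutate at $i$, replace $T_\bs$ by $T_\bs(y_i,1)$ and apply \eqref{eq:ymutation}. The new functions are primitive monomials on the new torus, with data
\begin{equation}\label{eq:tropical}
m_i'=-m_i,\quad n_i'=-n_i,\qquad m_j'=m_j+[b_{ij}]_+m_i,\quad n_j'=n_j+[-b_{ji}]_+n_i.
\end{equation}
Indeed, the formula for $m_j'$ follows by substitution. For $j\neq i$, the pair $(m_j,n_j)$ is either fixed or moved by the transvection $n\mapsto n-\langle n,m_i\rangle n_i$, which preserves $N$ and $\omega$.

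Let $\cV(\bs)$ be the set consisting of the prime divisors of $T_\bs$ and of the valuations $v_{y,a}$, $a\geq1$, for which $y$ occurs at least $a$ times in the list.

\begin{lem}\label{lem:invariance}
The set $\cV(\bs)$ is invariant under mutation. Consequently, with $\bs'$ running over the mutation class of $\bs$,
\[
\bigcap_{\bs'}\C[T_{\bs'}]=\{f\in K\colon v(f)\geq0\text{ for all }v\in\cV(\bs)\}.
\]
\end{lem}

\begin{proof}
Mutate at $i$, and use primes for the new seed. The two tori agree away from $\{1+y_i=0\}$, so they share all other divisors.

Suppose that $y_i$ occurs $\alpha\geq1$ times in the list and $y_i^{-1}$ occurs $\beta$ times. Together with the divisor $\{1+y_i=0\}$, they contribute the valuations $v_{y_i,a}$ for $-\beta\leq a\leq\alpha$. After mutation the two counts are $\alpha-1$ and $\beta+1$, and $v'_{y_i,a}=v_{y_i,a+1}$. So this contribution is unchanged.

Now let $y_j\neq y_i^{\pm1}$ and let $v=v_{y_j,a}$ with $a\geq1$. We have $v(y_i)=ab_{ji}$, and therefore
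\[
v(1+y_i)=-a[-b_{ji}]_+.
\]
When $b_{ji}=0$, this holds because $1+y_i$ and $1+y_j$ define different prime divisors of $T_\bs(y_j,a)$. It follows that $v(z'^u)=a\langle n_j',u\rangle$. By \eqref{eq:ymutation}, the ratio $y_j'/y_j$ is a power of $1+y_i$ if $v(y_i)>0$, a power of $1+y_i^{-1}$ if $v(y_i)<0$, and equal to $1$ otherwise. In each case it restricts to $1$ on the divisor of $v$, so $v(1+y_j')>0$. Lemma~\ref{lem:classify} gives $v=v'_{y_j',a}$. Finally, $y_j'$ occurs in the new list as often as $y_j$ occurs in the old one. This proves invariance.

So every divisor of every $T_{\bs'}$ belongs to $\cV(\bs)$. Conversely, mutating at $a$ copies of $y$ produces the torus $T_\bs(y,a)$, on which $v_{y,a}$ is a divisor. The equality follows because tori are normal.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cluster}]
Start with $\sigma\colon T\to X$ from Theorem~\ref{thm:torus}. Since $\sigma$ is birational, all but finitely many prime divisors of $X$ are divisors of $T$. By Lemmas~\ref{lem:divisors} and~\ref{lem:classify}, the others have the form $v_{y,a}$. Form a $y$-seed $\bs$ on $T$ by listing each such $y$ as many times as the largest $a$ that occurs with it.

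Every prime divisor of $X$ belongs to $\cV(\bs)$. Since $X$ is normal, a function which is nonnegative on $\cV(\bs)$ lies in $\C[X]$. Conversely, let $f\in\C[X]$. Then $f\in\C[T]$, because $\sigma$ is a morphism. By \eqref{eq:valuation}, $v_{y,a}(f)$ is a concave function of $a$. It is nonnegative at $a=0$ and at the largest $a$ that occurs with $y$, hence in between. Lemma~\ref{lem:invariance} now gives
\begin{equation}\label{eq:intersection}
\C[X]=\bigcap_{\bs'}\C[T_{\bs'}].
\end{equation}

We translate this into cluster variables. Choose $n_{s+1},\dots,n_t\in N$ so that $n_1,\dots,n_t$ span $N$, and let $\tilde B=(\langle n_j,m_i\rangle)$. Define $c_i$ by $y_i=c_iz^{m_i}$. The formula
\[
z^u=\prod_{j=1}^tx_j^{\langle n_j,u\rangle}
\]
embeds $M$ as a saturated sublattice of $\Z^t$ which contains the columns of $\tilde B$. It identifies our $y_i$ with those of Section~\ref{subsecn:bgclusters}, and $\C[T]$ with the degree zero part of the initial Laurent ring. Mutate at $i$, applying \eqref{eq:tropical} to all of the $n_j$. By \eqref{eq:exchange},
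\[
\prod_j(x_j')^{\langle n_j',u\rangle}={\rm const}\cdot z^u(1+y_i)^{-\langle n_i,u\rangle}.
\]
The $n_j'$ still span $N$. So these monomials form a saturated lattice of the same rank as $M$, and they are all of the degree zero monomials in the new cluster. On both sides the $y$-variables follow \eqref{eq:ymutation}, so the new extended exchange matrix is $(\langle n_j',m_l'\rangle)$. By induction, $\C[T_{\bs'}]$ is the degree zero part of the Laurent ring of the corresponding cluster for every $\bs'$. Thus \eqref{eq:intersection} says that $\C[X]=\Aup(\tilde B,c)_0$.

For (1), the intersection pairing is unimodular, so every $\delta_i$ equals $1$. Up to the choice of orientation, $b_{ji}$ is then the intersection number of $m_j,m_i\in H_1(\Sigma,\Z)$. Primitive classes are represented by simple closed curves.

For (2), $X$ is smooth and symplectic. Each $T_{\bs'}\to X$ is birational and \'etale, hence an open immersion. Each prime divisor of $X$ meets one of these tori, by the proof of Lemma~\ref{lem:invariance}.
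\end{proof}

\begin{rmk}
Several $y_i$ may be multiples of the same character $z^m$. Mutating at all of them is a single transformation with exchange polynomial $\prod_i(1+c_iz^m)$. This is how the generalized exchange relations of \cite{CS} appear in the present setting.
\end{rmk}

\section{Examples}\label{secn:examples}

\subsection{Closed orbifolds}
Let $O$ be a closed oriented hyperbolic orbifold with cone points of orders $p_1,\dots,p_r$, where $r\geq1$. Let $S$ be the complement of small disks around the cone points. Since $\pi_1(S)$ is free, a Fuchsian representation of $O$ lifts to $\pi_1(S)\to\SL_2$. Its $(k-1)$st symmetric power is irreducible. Let $X(O,k)$ be the $\SL_k$ character variety containing it. This variety contains lifts of all representations in the Hitchin component of $O$, which is studied in \cite{ALS}.

\begin{cor}\label{cor:hitchin}
Suppose that $k$ is not of the form $a\cdot{\rm lcm}(p_1,\dots,p_r)$ with $a\geq2$ an integer. Then $X(O,k)$ is rational and has a cluster structure as in Theorem~\ref{thm:cluster}.
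\end{cor}

\begin{proof}
At a cone point of order $p$, the eigenvalues are a common scalar times $k$ consecutive powers of $e^{2\pi i/p}$. If $p$ does not divide $k$, their multiplicities are all $1$ or take two consecutive values, so $d=1$. If every $p_j$ divides $k$, then $d=\gcd_j(k/p_j)=k/{\rm lcm}(p_1,\dots,p_r)$.
\end{proof}

\begin{example}
For the $(2,3,7)$ triangle group, the corollary applies to every $k$ other than $84,126,168,\dots$. None of the three classes is regular once $k\geq8$, and none has a simple eigenvalue once $k\geq14$.
\end{example}

\subsection{Other classes}

\begin{example}[Prime rank]
The number $d$ divides $k$, and it is smaller than $k$ as soon as one class is nonscalar. So when $k$ is prime, Theorem~\ref{thm:cluster} covers every character variety except the twisted character varieties of closed surfaces.
\end{example}

\begin{example}[One puncture]
Let $S$ have genus $g\geq1$ and one puncture. Take a generic semisimple class in $\GL_k$ with two eigenvalues, of coprime multiplicities $a$ and $b$. Then $\dim X=(2g-2)k^2+2ab+2$ \cite{HLRV}. So $X$ contains, as a dense open subset, the torus of rank one local systems on a closed surface of genus $(g-1)k^2+ab+1$.
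\end{example}

\begin{example}[Rank two]
Take $k=2$ with regular classes, and cut along the arcs of an ideal triangulation. On the stratum where adjacent lines are distinct, each triangle carries three distinct lines in a plane. In \eqref{eq:triple}, only $W$ is nonzero. The move of Section~\ref{secn:proofs} replaces the triangle by a rank one hexagon with monodromy $-1$. These hexagons are the neighborhoods of the branch points in the double cover used in \cite{GMN}.
\end{example}

\begin{rmk}
The seed in Theorem~\ref{thm:cluster} depends on the arcs chosen in Section~\ref{secn:reduction}, and we have no closed formula for its quiver. We do not know whether different choices give mutation equivalent seeds. We also do not know whether $e=d$ in Theorem~\ref{thm:birational}.
\end{rmk}

\section{Proof of Lemma~\ref{lem:triangle}}\label{secn:proofs}

We replace the triangle $F$ by a diagram which records the subquotients of a triple of subspaces but omits the ambient space.

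\subsection{The strata}
The marked points of $F$ make the monodromy around $\partial F$ a fixed scalar. Rescale the isomorphism of one of the three matched pairs along $\partial F$ so that this scalar becomes $1$. This rescales the transport along two other boundary edges, and we compensate with a marked point next to each. The stack and the form are unchanged. So we may assume that $F$ has no marked points.

The three grids of $F$, with their matched middle lines, now amount to a triple $(V;A_1,A_2,A_3)$ of proper nonzero subspaces whose pairwise intersections have prescribed dimensions. Partition $\cM(\Phi)$ according to the orbit $\cT$ of this triple, and fix one orbit.

Throughout, $\{i,j,l\}=\{1,2,3\}$. We name the following subquotients:
\begin{align*}
V_{123}&=A_1\cap A_2\cap A_3, & V_{ij}&=(A_i\cap A_j)/V_{123},\\
V_\emptyset&=V/(A_1+A_2+A_3), & V_i&=(A_1+A_2+A_3)/(A_j+A_l),\\
E_{ij}&=A_i/(A_i\cap A_j)=(A_i+A_j)/A_j, & P_i&=A_i/(A_i\cap A_j+A_i\cap A_l),\\
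Q_j&=E_{ij}\cap E_{lj}\subset V/A_j.
\end{align*}
Here $V_{ij}=V_{ji}$, while $E_{ij}$ depends on the order of its indices. We have $V_{il}\subset Q_j\subset E_{ij}$, with $E_{ij}/V_{il}=P_i$ and $E_{ij}/Q_j=V_i$. Put
\[
W_{ij}=Q_j/V_{il}=\ker(P_i\to V_i).
\]
For a standard triple \eqref{eq:triple}, the spaces $V_I$ are the summands of the same name, and each $W_{ij}$ is a copy of $W$.

\subsection{The new net}
The three old grids meet the rest of the net only through their twelve outer lines
\begin{equation}\label{eq:frame}
A_i\cap A_j\to A_i\to E_{ij},\qquad E_{ij}\to V/A_j\to V/(A_i+A_j).
\end{equation}
Delete $F$ and the old grids. Add six {\sl face grids} and six {\sl edge grids}, of the shapes
\[
(A_i;\,A_i\cap A_j,\,A_i\cap A_l),\quad(V/A_j;\,E_{ij},\,E_{lj})\qquad\text{and}\qquad(E_{ij};\,V_{il},\,Q_j)
\]
respectively. We refer to each grid by its center. The middle lines of the face grids are exactly the lines \eqref{eq:frame}. They inherit the signs and the matchings of those lines.

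Each edge grid has two improper outer lines, $V_{il}\to V_{il}\to0$ and $0\to V_i\to V_i$, which we leave unmatched. Every remaining line occurs in exactly two of the new grids, and we match its two occurrences:
\[
\begin{array}{cll}
&\text{line}&\text{grids}\\ \hline
(1)&V_{123}\to A_i\cap A_j\to V_{ij}&A_i,\ A_j\\
(2)&V_l\to V/(A_i+A_j)\to V_\emptyset\quad&V/A_i,\ V/A_j\\
(3)&V_{il}\to E_{ij}\to P_i&A_i,\ E_{ij}\\
(4)&Q_j\to E_{ij}\to V_i&V/A_j,\ E_{ij}\\
(5)&V_{il}\to Q_j\to W_{ij}&E_{ij},\ E_{lj}\\
(6)&W_{ij}\to P_i\to V_i&E_{ij},\ E_{il}.
\end{array}
\]

We check the signs. In the old grid $(V;A_i,A_j)$, let $\epsilon(i,j,l)$ be the sign of the middle line through $A_i$. The sign rules for $\Phi$ say that $\epsilon$ is alternating. The two lines \eqref{eq:frame} have signs $\epsilon(i,j,l)$ and $-\epsilon(i,j,l)$. So the middle lines of each face grid have opposite signs. In the face grids, lines (3) and (4) have signs $\epsilon(i,j,l)$ and $-\epsilon(i,j,l)$. Their partners, the middle lines of the edge grid $E_{ij}$, therefore get opposite signs as required. The two occurrences of a line of type (1), (2), (5), or (6) differ by a transposition of the indices, so their signs are opposite.

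Next we read off the boundary graph from the table. Each nonzero space in \eqref{eq:frame} is carried by one path in the new grids, joining the two lines of \eqref{eq:frame} which contain it. The same was true in the old grids. So the old sheets other than $F$ stay attached as before. The other nonzero entries form new circles. There is one for each $V_I$, one for each $P_i$, one for each $Q_j$, and the hexagon
\[
W_{12},\ W_{32},\ W_{31},\ W_{21},\ W_{23},\ W_{13}.
\]
Cap each circle with a disk, and mark the disk of the hexagon with the scalar $-1$. This defines a net $\Phi'$.

Every new entry is a subquotient of some $A_i$ or $V/A_i$, so it has smaller rank than $F$. Condition (2) of Definition~\ref{defn:reduces} holds because $\dim V=\dim A_1+\dim V/A_1$.

\subsection{The contraction}
Let $\cP$ be the stack parametrizing the twelve new grids and the isomorphisms in the table, with the prescribed monodromy around the new circles. A triple gives such data through its subquotients. The monodromy is trivial around each new circle other than the hexagon, since all entries on such a circle are the same subquotient. For the hexagon, take $a_i\in A_i$ with $a_1+a_2+a_3=0$. The successive identifications are
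\[
a_1\equiv-a_3\pmod{A_2},\qquad-a_3\equiv a_2\pmod{A_1},\qquad a_2\equiv-a_1\pmod{A_3}.
\]
So the monodromy is $-1$, and we have a morphism $\cT\to\cP$. It preserves the diagram \eqref{eq:frame}. Hence our stratum of $\cM(\Phi)$ is $\cT\times_\cP\cM(\Phi')$, and it suffices to show that $\cT\to\cP$ is a contraction.

Let $\cP^{\rm sp}\to\cP$ parametrize splittings of all twelve grids which are respected by the isomorphisms in the table. Such splittings can be chosen in three stages.
\begin{itemize}
\item Split the lines (1), (2), (5), and (6) arbitrarily.
\item The rim of an edge grid consists of lines (5), (6), and two improper lines. Extend its splitting to the grid. This splits the lines (3) and (4).
\item The rim of a face grid consists of lines of types (1) and (3), or of types (2) and (4). Extend its splitting to the grid.
\end{itemize}
The first stage is an affine bundle, and so are the other two by Lemma~\ref{lem:rim}. Thus $\cP^{\rm sp}\to\cP$ is a tower.

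A split grid is determined by its corners, and an isomorphism of split lines is determined by its two ends. The corners $P_i$ and $Q_j$ of the face grids are identified with $W_{ij}\oplus V_i$ and $V_{il}\oplus W_{ij}$ through the edge grids. Each of these corners has two such identifications, and the disk on its circle determines one from the other. So a point of $\cP^{\rm sp}$ is equivalent to the entries named $V_I$ and $W_{ij}$, with the isomorphisms between them. These lie on one circle for each $I$ and on the hexagon, and each circle has prescribed scalar monodromy. A point of $\cP^{\rm sp}$ is therefore just a collection of nine vector bundles $V_I,W$. That is, $\cP^{\rm sp}=BL$, with $L$ as in Lemma~\ref{lem:triple}.

The standard triple built from nine bundles comes with evident splittings, and these return the same nine bundles. So the composite $BL\to\cT\to\cP$ is the tower $\cP^{\rm sp}\to\cP$. The first arrow is a tower by Lemma~\ref{lem:triple}. Hence $\cT\to\cP$ is a contraction.

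It remains to compare the forms. Over a field $K$, put the triple in standard form and choose connections on the $V_I$ and on $W$. The resulting connection on $V$ preserves each $A_i$, so it induces connections on all old and new grids. These are constant on $F$, on each new disk, and along each path carrying a space of \eqref{eq:frame}. Thus $F$ and the new disks have area zero, and the other sheets have the same area in $\Phi$ and $\Phi'$. This proves condition (1) of Definition~\ref{defn:reduces} and completes the proof of Lemma~\ref{lem:triangle}. \qed

\end{document}
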